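# Deconfinement of non-abelian lattice Yang–Mills theory in five and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Wilson's lattice gauge theory on $\mathbb Z^d$, $d\ge5$, obeys a perimeter law at weak coupling. The result holds for every compact matrix group, every representation and every translation-invariant Gibbs measure. In particular, $\mathrm{SU}(N)$ and $\mathrm U(N)$ lattice Yang–Mills theories have a zero-temperature deconfinement transition in every dimension above four. In $d=4$ the same proof shows that the string tension vanishes faster than every power of the coupling.

## 1. Introduction

Let $G\subset \mathrm U(N)$ be a closed subgroup, $d\ge3$ and $\beta>0$. A configuration assigns $U_{xy}=U_{yx}^{-1}\in G$ to each oriented edge of $\mathbb Z^d$. A *Gibbs measure* is a DLR measure for the weight
$$\exp\Big(\beta\sum_p \operatorname{Re}\operatorname{Tr}U_p\Big)\prod_e dU_e ,$$
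where $U_p$ is the holonomy around the plaquette $p$ and $dU_e$ is Haar measure. Our $\beta$ is $N$ times the 't Hooft parameter of [SZZ, N]. Every limit point of the measures on large tori is a translation-invariant Gibbs measure.

Fix a continuous unitary representation $\rho$ of $G$ of dimension $r$. For the boundary $\gamma$ of an $R\times T$ rectangle in a coordinate plane, put
$$W(R,T)=\frac1r\,\mathbb E\operatorname{Re}\operatorname{Tr}\rho(U_\gamma),\qquad \sigma=-\lim_{R,T\to\infty}\frac{\log W(R,T)}{RT}.$$
Section 2 shows that the *string tension* $\sigma$ exists in every translation-invariant Gibbs measure. Wilson's criterion for confinement is the area law $\sigma>0$ [W]. For $\mathrm{SU}(N)$, four is expected to be the critical dimension: confinement should hold at all $\beta$ when $d\le4$, and fail at large $\beta$ when $d\ge5$. Creutz gave numerical evidence for this in 1979 [Cr].

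### Previous results

*Confinement.* The area law and a mass gap at small $\beta$ are due to Osterwalder and Seiler [OS]. They were extended to the 't Hooft regime by Shen–Zhu–Zhu [SZZ], Cao–Nissim–Sheffield [CNS] and Nissim [N]. In $d=3$, the $\mathrm U(1)$ theory confines at all couplings; see [GM] for the Villain action and the preprint [To] for the Wilson action and for $\mathrm U(N)$.

*Deconfinement.* A perimeter law at large $\beta$ is known for finite groups (see [Se2]) and for $\mathrm U(1)$ in $d\ge4$ [Gu, FS, Ki]. For $\mathrm{SU}(N)$ and $\mathrm U(N)$, deconfinement is known at positive temperature, that is, with a fixed finite period in one direction [BS, TY]. The threshold there diverges with the period. A perimeter law is also known for an $\mathrm{SU}(2)$ loop expectation constrained to exclude thick vortices [KT]. To my knowledge, zero-temperature deconfinement for the defining representation of $\mathrm{SU}(N)$ or $\mathrm U(N)$, $N\geq2$, was open in every dimension.

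*Upper bounds on $\sigma$.* For these groups the best bound I know is Seiler's $\sigma\le-\log W(1,1)$ [Se1], which is of order $1/\beta$.

### New results

**Theorem 1 (perimeter law).** *Let $d\ge5$. There are $\beta_0,C<\infty$, depending only on $d,G,\rho$, such that for all $\beta\ge\beta_0$, every translation-invariant Gibbs measure satisfies*
$$W(R,T)\ \ge\ e^{-C(R+T)/\beta}\qquad\text{for all }R,T\ge1 .$$

Thus $\sigma=0$, and the quark potential $-\lim_T T^{-1}\log W(R,T)$ is at most $C/\beta$ at every distance $R$. For the defining representation of $\mathrm{SU}(N)$ or $\mathrm U(N)$ we have $\sigma>0$ at small $\beta$ [OS]. **These theories therefore have a deconfinement transition in every $d\ge5$.** An upper bound of perimeter type holds at all couplings [SY], so the form of the decay in Theorem 1 is optimal.

**Theorem 2 (dimensions three and four).** *For large $\beta$, uniformly over translation-invariant Gibbs measures,*
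$$\sigma\le e^{-c(\log\beta)^2}\quad(d=4),\qquad\qquad \sigma\le C_\varepsilon\,\beta^{-2+\varepsilon}\quad(d=3,\ \text{any }\varepsilon>0).$$
*The positive constants depend only on $G,\rho$ and $\varepsilon$.*

For $\mathrm{SU}(N)$ the exponent $2$ in $d=3$ is the predicted one. In $d=4$ the prediction is $e^{-c\beta}$, which we do not reach. We do not claim uniformity in $N$.

### Outline

The proof uses no cluster expansion and no effective action.

1. Every periodic Gibbs measure is reflection positive in all coordinate and diagonal mirrors simultaneously (Theorem 3).
2. Add Gaussian noise of variance $1/\beta$ to the edge variables. Then a gauge-invariant Lipschitz function $f$ of a box of side $L$ in a hyperplane has variance at most $CL\operatorname{Lip}(f)^2/\beta$ (Theorem 4).
3. We construct block fields at scale $L$ whose squared Lipschitz constant is about $L^{3-d}$, with no small-field assumption. Their gauge-invariant functions therefore have variance about $L^{4-d}/\beta$.
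4. A nearly deterministic, reflection positive gauge field must be nearly flat. This closes an induction over scales.
5. Flatness at all scales gives a quark–antiquark trial state of bounded energy. Two diagonal reflections convert this into a bound on ordinary Wilson loops.

Step 2 is in the spirit of the infrared bounds of [FSS, BS]. Coordinate and diagonal reflections have been used together for spin systems, for example in [ADC, Q]. Step 3 draws on Bałaban's averaging [Ba], on multiscale synchronization [AMMSS], and on the canonical-path method for Markov chains.

**Notation.** Coordinates are $x_0,\dots,x_k$ with $k=d-1$, and *the slice* is $\{x_0=0\}\cong\mathbb Z^k$. The translation $\tau_x$ moves the support of a function by $x$. For matrices, $\langle A,B\rangle=\operatorname{Re}\operatorname{Tr}AB^*$ and $|A|^2=\langle A,A\rangle$. For families of matrices these quantities are summed. A *contraction* has operator norm at most $1$. By the DLR equations, every Gibbs measure is invariant under the gauge transformations $U_{xy}\mapsto g_xU_{xy}g_y^{-1}$.

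## 2. All periodic Gibbs measures are reflection positive

Split each edge at its midpoint. Given $U$, sample half-edge variables $(u_{xy},u_{yx})$ independently for each edge, uniformly among the pairs in $G^2$ with $u_{xy}u_{yx}^{-1}=U_{xy}$. Paths may now begin or end at midpoints, and lattice symmetries permute the variables $u$.

A *mirror* $\Pi$ is a hyperplane $\{x_i=s\}$ with $s\in\frac12\mathbb Z$, or $\{x_i\pm x_j=s\}$ with $i\ne j$ and $s\in\mathbb Z$. Let $\theta$ be the reflection in $\Pi$, and let $\Pi_+$ be one of its closed sides. A plaquette is *cut* if it lies in neither closed side. For a cut plaquette $p$, let $A_p$ be the holonomy along the half of its boundary in $\Pi_+$. Then $\operatorname{Re}\operatorname{Tr}U_p=\langle A_p,\theta A_p\rangle$.

Call a measure *reflection positive* (RP) in $\Pi$ if it is $\theta$-invariant and
$$\mathbb E\Big[\overline{\theta F}\,F\,\exp\Big(-\beta\sum_{p\in S}\langle A_p,\theta A_p\rangle\Big)\Big]\ge0 \tag{2.1}$$
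for every finite set $S$ of cut plaquettes and every bounded measurable function $F$ of the half-edges in $\Pi_+$. The case $S=\emptyset$ is the usual notion, and it gives a Cauchy–Schwarz inequality for the form $\mathbb E[\overline{\theta F}F']$.

It suffices to check (2.1) for continuous local $F$. Hence the set $\mathcal R_\Pi$ of Gibbs measures that are RP in $\Pi$ is convex and weakly compact. A measure is *periodic* if it is invariant under a finite-index subgroup of $\mathbb Z^d$.

**Theorem 3.** *For every $\beta>0$, every periodic Gibbs measure is RP in every mirror. In particular, it is invariant under all lattice symmetries.*

**Lemma 2.1.** *Let $\mu$ be a periodic Gibbs measure, and let $f$ be a real continuous function of finitely many edges in the interior of $\Pi_+$. There is a periodic $\nu\in\mathcal R_\Pi$ with $\nu(f)\ge\mu(f)$.*

*Proof.* Choose mutually orthogonal periods $v_1,\dots,v_d$ of $\mu$, with $v_1$ normal to $\Pi$ and with $f$ supported strictly between $\Pi$ and $\Pi+v_1$. Let $\mu_L$ be the Wilson measure on the torus $\mathbb Z^d/\langle 2Lv_1,\dots,2Lv_d\rangle$. The mirrors $\Pi+jv_1$ cut this torus into $2L$ slabs. Each of the corresponding reflections fixes two opposite hyperplanes pointwise and exchanges the two halves between them.

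The measure $\mu_L$ satisfies (2.1) for these reflections, by the argument of [OS]. Condition on the variables lying in the fixed hyperplanes. Under Haar measure the two halves are then independent mirror images. For each cut $p\notin S$, expand $e^{\beta\langle A_p,\theta A_p\rangle}$ in a power series. This writes the expectation as a sum of squared moduli with nonnegative coefficients.

Let $h$ be the sum of the $(2L)^{d-1}$ translates of $f$ by $\mathbb Zv_2+\dots+\mathbb Zv_d$. Put $H=\sum_{j=0}^{2L-1}\tau_{jv_1}h$, and let $H^\#$ be the sum of the $2L$ images of $h$ under successive reflections.

We use the chessboard estimate [FILS]: if $F_j\ge0$ is supported in slab $j$, and $F_j^\#$ is the product of its $2L$ reflected images, then
$$\mu_L\Big(\prod_jF_j\Big)\le\prod_j\mu_L(F_j^\#)^{1/(2L)}.$$
For $\delta>0$ it gives $\mu_L(e^{\delta H})\le\mu_L(e^{\delta H^\#})$.

Consider the edges of a fundamental box, with a boundary layer of fixed width removed. By the DLR equations, their laws under $\mu_L$ and $\mu$ agree up to a factor $e^{O(L^{d-1})}$. Jensen's inequality therefore gives, uniformly in $\delta\le1$,
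$$\log\mu_L(e^{\delta H})\ge\delta(2L)^d\mu(f)-O(L^{d-1}).$$

Let $\nu_L$ be the probability measure proportional to $e^{\delta H^\#}\mu_L$. It satisfies (2.1), because $e^{\delta H^\#}$ is a function of one half times its mirror image. By symmetry and the nonnegativity of relative entropy,
$$\delta(2L)^d\nu_L(f)=\delta\,\nu_L(H^\#)\ge\log\mu_L(e^{\delta H^\#}).$$
Hence $\nu_L(f)\ge\mu(f)-O(1/(\delta L))$.

Take $\delta=L^{-1/2}$ and let $\nu$ be a limit point of $\nu_L$. It is periodic and RP in $\Pi$, and $\nu(f)\geq\mu(f)$. It is a Gibbs measure because each local conditional density of $\nu_L$ differs from Wilson's by a factor $e^{O(\delta)}$. ∎

**Lemma 2.2 (unique continuation).** *Two Gibbs measures that agree on the edges of a coordinate half-space are equal.*

*Proof.* Suppose $\mu$ and $\nu$ agree on $\{x_0\le0\}$. It suffices to show that they agree on $\{x_0\le1\}$.

Let $S$ be a finite set of edges of the slice, and let $\omega$ denote the other edge variables in $\{x_0\le0\}$. For $e\in S$, let $A_e$ be the holonomy of the three-edge detour around $e$ through $\{x_0=1\}$. Given all other edges, the density of $U_S$ at $v\in G^S$ has the form
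$$w(v,\omega)\,e^{\beta\langle v,A\rangle}/z(A,\omega),$$
with $w$ and $z$ positive and continuous.

For a bounded real function $\varphi(\omega)$, define a signed measure on $G^S$ by
$$\kappa(\cdot)=(\mu-\nu)\big(\varphi(\omega)\,z(A,\omega)^{-1}\mathbf 1_{A\in\,\cdot}\big).$$
The measures $\mu$ and $\nu$ agree on all functions $\varphi(\omega)\varphi'(U_S)/w(U_S,\omega)$. Hence $\int e^{\beta\langle v,a\rangle}\kappa(da)=0$ for all $v\in G^S$. Integrating against $\kappa(dv)$ gives
$$\sum_{n\ge0}\frac{\beta^n}{n!}\Big|\int a^{\otimes n}\kappa(da)\Big|^2=0,$$
with tensor powers taken over $\mathbb R$. So all moments of $\kappa$ vanish, and $\kappa=0$.

Thus $(A,\omega)$ has the same law under $\mu$ and $\nu$. By the DLR equations, so does $(A,\omega,U_S)$. Every gauge-invariant local function on $\{x_0\le1\}$ is a function of such a triple, since a gauge transformation on $\{x_0=1\}$ sets the edges between the two hyperplanes to $I$. Both measures are gauge invariant, so they agree on $\{x_0\le1\}$. ∎

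*Proof of Theorem 3.* Let $\mu$ be a periodic Gibbs measure, and first let $\Pi$ be a coordinate mirror. By Lemma 2.1 and Hahn–Banach separation, $\mu$ agrees with some $\nu\in\mathcal R_\Pi$ on the edges in the interior of $\Pi_+$. By Lemma 2.2, $\mu=\nu$. The coordinate reflections generate all translations, so every periodic Gibbs measure is translation invariant.

Now let $\Pi$ be diagonal. We now know that both measures in Lemma 2.1 are translation invariant. Its conclusion therefore holds for every real continuous local $f$, wherever it is supported. Hahn–Banach separation gives $\mu\in\mathcal R_\Pi$. ∎

From now on $\mathbb E$ refers to a translation-invariant Gibbs measure. The next lemma reduces Theorem 1 to the construction of a trial state.

Let $\Psi$ be a measurable function of the edges in $\{x_0=0,\ 0\le x_1\le R\}$, with values in the $r\times r$ contractions. Let $\Sigma_t$ and $\Sigma_t'$ be the $\rho$-holonomies of the straight paths from $0$ to $te_0$ and from $Re_1$ to $Re_1+te_0$. Put
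$$W_\Psi(t)=\frac1r\,\mathbb E\big\langle\Psi\,\Sigma_t',\ \Sigma_t\,\tau_{te_0}\Psi\big\rangle .$$

**Lemma 2.3.** *The sequence $W_\Psi(t)$, $t\ge0$, is nonnegative, log-convex and nonincreasing. Moreover $W(R,R)\ge W_\Psi(R)^4$.*

*Proof.* Split both straight paths at a mirror $\{x_0=h\}$. The integrand becomes the inner product of $\Psi$ and $\tau_{te_0}\Psi$, each transported to the mirror. Taking $h=t/2$ gives $W_\Psi(t)\ge0$. Taking $h=(t-1)/2$ and applying Cauchy–Schwarz gives $W_\Psi(t)^2\le W_\Psi(t-1)W_\Psi(t+1)$. A bounded log-convex sequence is nonincreasing.

Let $\theta$ be the reflection in $\{x_0=x_1\}$. The contractions $\Psi\Sigma_R'$ and $\Sigma_R\,\tau_{Re_0}\Psi$ are supported on opposite sides of this mirror. Hence
$$W_\Psi(R)^2\le\frac1r\mathbb E\big\langle\Psi\Sigma_R',\ \theta\Psi\,\theta\Sigma'_R\big\rangle=\frac1r\mathbb E\big\langle\Sigma_R'(\theta\Sigma_R')^*,\ \Psi^*\,\theta\Psi\big\rangle .$$
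The last two contractions are supported on opposite sides of $\{x_0+x_1=R\}$. The first is the holonomy along two adjacent sides of the square $[0,R]^2$. A second application of Cauchy–Schwarz bounds the right side by $W(R,R)^{1/2}$. ∎

Taking $\Psi$ to be the straight holonomy shows, as in [Se1], that $W(R,T)$ is nonincreasing and log-convex in each variable. Since $W(R,0)=W(0,T)=1$, the string tension exists and
$$\sigma=\inf_{R,T\ge1}\ \frac{-\log W(R,T)}{RT}. \tag{2.2}$$

## 3. A concentration inequality

On each edge of the slice let $\xi_{xy}=\xi_{yx}^*$ be a standard Gaussian vector in the real Hilbert space $M_N(\mathbb C)$, independent of everything else. Define the *noisy field*
$$X_{xy}=U_{xy}+\beta^{-1/2}\xi_{xy}.$$
Gauge transformations act on $X$ as they do on $U$. For a real Lipschitz function $f$ of finitely many edges, the Gaussian Poincaré inequality gives
$$\operatorname{Var}(f(X)\mid U)\le\operatorname{Lip}(f)^2/\beta. \tag{3.1}$$

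**Theorem 4.** *Let $\beta>0$ and let the Gibbs measure be ergodic under translations. Let $f$ be a bounded, real, gauge-invariant Lipschitz function of the edges inside a cube of $L^k$ sites in the slice. Then*
$$\operatorname{Var}f(X)\le C(d)\,\frac L\beta\,\operatorname{Lip}(f)^2 .$$

We first bound increments in the direction $e_0$, and then transfer the bound to the other directions.

Let $S$ be a finite set of oriented edges of the slice. For $e\in S$, the mirror $\{x_0=\frac12\}$ cuts the plaquette above $e$. Let $A_e$ and $A'_e$ be the holonomies along its lower and upper halves, both oriented like $e$. Then $A=(A_e)$ is a gauge transform of $U_S$, and $A'$ is a gauge transform of $U_{S+e_0}$.

**Lemma 3.1.** *Let $f:M_N(\mathbb C)^S\to\mathbb R$ be bounded and Lipschitz, and put $F(a)=\mathbb Ef(a+\beta^{-1/2}\xi)$. Then*
$$\mathbb E\,|F(A)-F(A')|^2\le\operatorname{Lip}(f)^2/\beta .$$

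*Proof.* Put $\zeta=\beta^{-1/2}\xi$ and $Z=A+A'+\zeta$. Since $|A|$ and $|A'|$ are constant, the conditional density of $Z$ at $z$ is a constant times
$$e^{-\beta|z|^2/2}\;e^{\beta\langle z,A\rangle}\,e^{\beta\langle z,A'\rangle}\;e^{-\beta\langle A,A'\rangle}.$$
Apply (2.1) for each $z$ and integrate. This gives $\mathbb E[H(A,Z)H(A',Z)]\ge0$ for every bounded real $H$.

Take $H(a,z)=F(a)-f(z-a)$, and write
$$D=F(A)-F(A'),\qquad \mathcal N=f(A+\zeta)-F(A),\qquad \mathcal N'=f(A'+\zeta)-F(A').$$
Then $H(A,Z)=D-\mathcal N'$ and $H(A',Z)=-D-\mathcal N$. Both $\mathcal N$ and $\mathcal N'$ have mean zero given $(A,A')$. Hence $\mathbb ED^2\le\mathbb E[\mathcal N\mathcal N']$. By Cauchy–Schwarz and the Gaussian Poincaré inequality, this is at most $\operatorname{Lip}(f)^2/\beta$. ∎

The next lemma is a lattice form of the relativistic inequality between momentum and energy.

**Lemma 3.2.** *For every bounded local function $F$ of the edges in the slice, every $1\le i\le k$ and every integer $s\ge1$,*
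$$\mathbb E|F-\tau_{se_i}F|^2\le88\,s\;\mathbb E|F-\tau_{e_0}F|^2 .$$

*Proof.* We may take $i=1$. Let $\mathcal H$ and $\mathcal H'$ be the Hilbert spaces obtained from the form $(F,F')=\mathbb E[\overline{\theta F}F']$ on bounded local functions, for the half-spaces $\{x_0\ge0\}$ and $\{x_0+x_1\ge0\}$ respectively.

If $x$ lies in the half-space, then $\tau_x$ acts on the corresponding space as a contraction with adjoint $\tau_{-\theta x}$. Indeed, with $y=x-\theta x$, repeated Cauchy–Schwarz gives
$$\|\tau_xF\|^2=(F,\tau_yF)\le\|F\|^{2-2^{1-n}}(F,\tau_{2^ny}F)^{2^{-n}},$$
and $(F,\tau_{2^ny}F)\le\sup|F|^2$.

Write $a=\tau_{e_0}$ and $b=\tau_{e_1}$.

- On $\mathcal H$, $b$ is unitary, and $0\le a\le1$ by RP in $\{x_0=\frac12\}$. Denote points of their joint spectrum by $(a,b)=(\lambda,z)$.
- On $\mathcal H'$, $a$ is normal, $b=a^*$, and the translation $ab^{-1}=\tau_{e_0-e_1}$ is unitary. Denote points of the spectrum of $a$ by $w$.

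*A comparison principle.* Let $Q$ be a finite linear combination of translations by vectors in the interior of both half-spaces. If $Q$ is self-adjoint on one of the two spaces, then its norm there is at most its norm on the other.

To see this, take a local $F$ in the first space, so that $\|Q^nF\|^2=\mathbb E[\overline{\theta F}\,Q^{2n}F]$. For a fixed large $n_0$, a translate of the other mirror separates the supports of $\theta F$ and $Q^{n_0}F$. The expectation is therefore a matrix element of $Q^{2n-n_0}$ between two fixed vectors of the other space. So $\limsup_n\|Q^nF\|^{1/n}$ is at most the norm of $Q$ there. Such $F$ are dense, and the spectral theorem gives the claim.

*Two applications.* For integers $t\ge1$ put
$$g(t)=t\,\|a^t(1-b)\|_{\mathcal H},\qquad g'(t)=t\,\|a^t(1-a)\|_{\mathcal H'}.$$
First take
$$Q=a^{2t}(1-ab)(1-ab^{-1})=(ab^{-1})\cdot a^{t-1}(1-ab)\cdot a^t(b-a).$$
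On $\mathcal H$ it acts as $\lambda^{2t}|1-\lambda z|^2\ge\frac14\lambda^{2t}|1-z|^2$. On $\mathcal H'$ use $|w|^{t-1}(1-|w|^2)\le2/t$ and $|\bar w-w|\le2|1-w|$. The principle gives $g(t)^2\le16g'(t)$.

Next take $Q=(ab)^t(1-a)(1-b)$ with $t$ even. On $\mathcal H'$ it acts as $|w|^{2t}|1-w|^2$. On $\mathcal H$ use $\lambda^{t/2}(1-\lambda)\le2/t$. The principle gives $g'(t)^2\le4g(t/2)$.

Thus $g(t)^4\le1024\,g(t/2)$. Since $g(1)\le2$, induction gives $g(t)\le11$ for every power of two $t$. In other words, $\lambda^t|1-z|\le11/t$ on the joint spectrum.

If $\frac12\le\lambda<1$, choose such a $t$ with $\frac14<t(1-\lambda)\le\frac12$. Then $\lambda^t\ge\frac12$, and so
$$|1-z|\le88(1-\lambda). \tag{3.2}$$
For $\lambda<\frac12$ this is trivial, and for $\lambda=1$ it follows by letting $t\to\infty$.

A function $F$ of the slice satisfies $\theta F=F$. With $m$ its spectral measure in $\mathcal H$,
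$$\mathbb E|F-\tau_{se_1}F|^2=\int|1-z^s|^2\,dm,\qquad\mathbb E|F-\tau_{e_0}F|^2=2\int(1-\lambda)\,dm.$$
Now use $|1-z^s|^2\le2s|1-z|$ and (3.2). ∎

*Proof of Theorem 4.* Assume $\operatorname{Lip}(f)=1$. Let $f_j$ be the average of the translates of $f$ by $Lx$, for $x\in\{0,\dots,2^j-1\}^k$. These translates depend on disjoint sets of edges, so $\operatorname{Lip}(f_j)\le2^{-jk/2}$.

The function $F_j=\mathbb E[f_j(X)\mid U]$ is gauge invariant, since gauge transformations preserve the law of the noise. Lemmas 3.1 and 3.2 give
$$\|F_j-\tau_{e_0}F_j\|_2\le\beta^{-1/2}2^{-jk/2},\qquad\|F_j-\tau_{se_i}F_j\|_2\le(88s/\beta)^{1/2}2^{-jk/2}. \tag{3.3}$$
The function $F_{j+1}$ is the average of the translates of $F_j$ by $\{0,2^jL\}^k$. Therefore
$$\|F_{j+1}-F_j\|_2\le k\,(88L/\beta)^{1/2}\,2^{-j(k-1)/2}.$$
This is summable because $k\ge2$. By (3.3) the limit of $F_j$ is invariant under all translations, so it is constant by ergodicity. Hence $\operatorname{Var}F_0\le C(d)L/\beta$. Adding (3.1) finishes the proof. ∎

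## 4. A globally Lipschitz block-spin map

This section is deterministic and takes place in the slice. Fix an integer $M\ge2$.

From now on $C$ denotes a constant depending only on $d,G,\rho$, and $C_M$ denotes a quantity of the form $CM^C$. Both may change from line to line. Neither depends on $\beta$, on the Gibbs measure, or on the level $n$ below.

### Truncation

Let $\chi$ be the function equal to $0$ on $[0,\frac13]$, equal to $1$ on $[\frac23,\infty)$, and linear in between. For a rectangular matrix $A$, define $\chi(A)$ by applying $\chi$ to the singular values in a singular value decomposition. Then $\chi(A)$ is a contraction. The map $\chi$ fixes partial isometries, and it commutes with adjoints and with multiplication by unitaries on either side. In every dimension,
$$|\chi(A)-\chi(A')|\le3|A-A'|. \tag{4.1}$$
To prove (4.1), extend $\chi$ to an odd function and pass to the Hermitian matrices $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$. For Hermitian $H,H'$ with eigenpairs $(\lambda_i,v_i)$ and $(\lambda_j',v_j')$,
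$$|\chi(H)-\chi(H')|^2=\sum_{i,j}|\chi(\lambda_i)-\chi(\lambda_j')|^2\,|v_i^*v_j'|^2\le9|H-H'|^2 .$$

### Block fields

The *blocks of level $n$* are the cubes $M^nz+\{0,\dots,M^n-1\}^k$, $z\in\mathbb Z^k$. They form a copy of $\mathbb Z^k$, with its own links, plaquettes and rectangular boxes. To a block $b$ attach the space $\mathcal E_b=\bigoplus_{x\in b}\mathbb C^r$.

A *field of level $n$* is a family of contractions $V_{bb'}:\mathcal E_{b'}\to\mathcal E_b$, indexed by pairs of equal or adjacent blocks, with $V_{b'b}=V_{bb'}^*$. We write $P_b=V_{bb}$. For a path $\gamma$ of blocks, $V_\gamma$ is the ordered product of the $V_{bb'}$ along it. For the trivial path at $b$ we set $V_\gamma=P_b$. Let $\gamma(b,b')$ be the shortest path from $b$ to $b'$ that adjusts the coordinates in the order $1,\dots,k$.

*Level $0$.* The representation $\rho$ is smooth, so it has a Lipschitz extension $\rho_1$ to $M_N(\mathbb C)$. Average $\rho(g)^{-1}\rho_1(gXh)\rho(h)^{-1}$ over $g,h\in G$, and then symmetrize under adjoints. This gives a Lipschitz extension $\tilde\rho$ with
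$$\tilde\rho(gXh)=\rho(g)\tilde\rho(X)\rho(h),\qquad\tilde\rho(X^*)=\tilde\rho(X)^* .$$
Set $P_x=I$ and $V_{xy}=\chi(\tilde\rho(X_{xy}))$. Then
$$|V_{xy}-\rho(U_{xy})|\le C\beta^{-1/2}|\xi_{xy}|. \tag{4.2}$$

*From level $n$ to level $n+1$.* For equal or adjacent blocks $B,B'$ of level $n+1$, define the block matrix
$$K_{BB'}=M^{-k}\Big[\tfrac12\big(V_{\gamma(b,b')}+V_{\gamma(b',b)}^*\big)\Big]_{b\subset B,\ b'\subset B'}:\ \mathcal E_{B'}\to\mathcal E_B .$$
It is a contraction, and $K_{B'B}=K_{BB'}^*$. Put
$$P_B=\chi(K_{BB}),\qquad V_{BB'}=\chi(P_BK_{BB'}P_{B'})\quad(B\ne B').$$

This defines a field at every level as a function of $X$. Three properties follow from the definition.

- $V_{bb'}$ depends only on the edges inside $b\cup b'$.
- A gauge transformation sends $V_{bb'}$ to $\hat g_bV_{bb'}\hat g_{b'}^*$, where $\hat g_b=\bigoplus_{x\in b}\rho(g_x)$.
- The construction up to level $n$ commutes with the translations and coordinate reflections that preserve the partition into blocks of level $n$.

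**Lemma 4.1.** *There is an integer $C_1\ge4$, depending only on $d$, such that the level-$n$ field on any box is a Lipschitz function of $X$ with constant at most $C\ell_n$, where*
$$\ell_n=(C_1M^{2-k})^{n/2}.$$

*Proof.* Let $\delta$ denote the difference between the values of a quantity for two fields of level $n$. For a nontrivial path $\gamma=\gamma(b,b')$ in $B\cup B'$, telescoping a product of contractions gives
$$|\delta V_\gamma|^2\le(k+1)M\sum_{e\in\gamma}|\delta V_e|^2.$$
A given link lies on $\gamma(b,b')$ for at most $(2M)^{k+1}$ pairs $(b,b')$ in $B\cup B'$, because it fixes $k-1$ of their $2k$ coordinates. Therefore
$$|\delta K_{BB'}|^2\le C(d)\,M^{-2k}\cdot M\cdot M^{k+1}\sum|\delta V_{bb'}|^2,$$
where the sum is over equal or adjacent blocks in $B\cup B'$. By (4.1),
$$|\delta P_B|\le3|\delta K_{BB}|,\qquad|\delta V_{BB'}|\le3\big(|\delta P_B|+|\delta K_{BB'}|+|\delta P_{B'}|\big).$$
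Summing over $B,B'$ shows that one step has squared Lipschitz constant at most $C_1M^{2-k}$. Now iterate. ∎

### Flatness and frames

A field is *flat* on a box $D$ if there are isometries $\phi_b:\mathbb C^r\to\mathcal E_b$ with $V_{bb'}=\phi_b\phi_{b'}^*$ for all equal or adjacent $b,b'\subset D$. Define the *defect* of the level-$n$ field by
$$\Delta_n(D)=\min_\phi\ \max_{b,b'\subset D}\ |V_{bb'}-\phi_b\phi_{b'}^*| ,$$
with the maximum over the same pairs. It is gauge invariant, nondecreasing in $D$, and $1$-Lipschitz in the field. A plaquette is a box of four blocks, so $\Delta_n(p)$ is defined.

A link $bb'$ is *exact* if $P_b$ and $P_{b'}$ are orthogonal projections of rank $r$, and $V_{bb'}$ is a partial isometry from the range of $P_{b'}$ onto the range of $P_b$.

For a block $b$ contained in a block $B$ of the next level, let $\iota_b:\mathcal E_b\to\mathcal E_B$ be the inclusion, and put
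$$J_b=\chi(M^{k/2}P_B\,\iota_b).$$

**Lemma 4.2.** *Let $D$ be a box made of at most $C$ blocks of level $n+1$.*

*(a) $\Delta_n(D)\le C_M\max_p\Delta_n(p)$, where $p$ runs over the level-$n$ plaquettes in $D$.*

*(b) $\Delta_{n+1}(D)\le C_M\Delta_n(D)$. If $\Delta_n(D)\le1/C_M$, then all links of level $n+1$ in $D$ are exact.*

*(c) If $b\subset B$ and $b'\subset B'$ are equal or adjacent level-$n$ blocks in $D$, then*
$$|J_bV_{bb'}J_{b'}^*-V_{BB'}|+|J_b^*P_BJ_b-P_b|\le C_M\Delta_n(D).$$

*Proof.* (a) Let $\delta=\max_p\Delta_n(p)$. Within each plaquette $b_1b_2b_3b_4$, the identities
$$P_bV_{bb'}=V_{bb'},\qquad V_{bb'}V_{b'b}=P_b,\qquad V_{b_1b_2}V_{b_2b_3}=V_{b_1b_4}V_{b_4b_3}$$
hold up to errors of norm at most $4\delta$. Two paths in $D$ of length at most $CM$ with the same endpoints are related by at most $CM^2$ moves, each of which exchanges two consecutive steps or inserts or removes a backtrack. For such paths, $V_\gamma$ therefore depends only on the endpoints, up to an error $C_M\delta$.

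Fix a block $b_0$ and an isometry $\phi$ with $|P_{b_0}-\phi\phi^*|\le\delta$. Put $\tilde\phi_b=V_{\gamma(b,b_0)}\phi$. Then
$$|\tilde\phi_b\tilde\phi_{b'}^*-V_{bb'}|+|\tilde\phi_b^*\tilde\phi_b-I|\le C_M\delta .$$
Replacing the singular values of $\tilde\phi_b$ by $1$ gives an isometry within distance $|\tilde\phi_b^*\tilde\phi_b-I|$ of $\tilde\phi_b$. This proves (a).

(b) and (c). Suppose first that the level-$n$ field is flat on $D$. Let $\Phi_B$ be the isometry $M^{-k/2}(\phi_b)_{b\subset B}$. Then
$$K_{BB'}=V_{BB'}=\Phi_B\Phi_{B'}^*,\qquad J_b=\Phi_B\phi_b^*.$$
So the new field is flat, and the left side of (c) vanishes. All the operators involved are $C_M$-Lipschitz functions of the level-$n$ field on $D$, with the maximum norm on fields. Comparing with the nearest flat field gives both inequalities.

If $\Delta_n(D)\le1/C_M$, the Hermitian operator $K_{BB}$ is within $\frac13$ of a projection of rank $r$. Hence $P_B$ is a projection of rank $r$. Likewise $P_BK_{BB'}P_{B'}$ is within $\frac13$ of $\Phi_B\Phi_{B'}^*$, so it has $r$ singular values of size at least $\frac23$. Its truncation is therefore a partial isometry between the two ranges. ∎

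Fix $n$, and let $b_j(x)$ be the level-$j$ block containing the site $x$. The *frame* at $x$ is the contraction
$$\psi_x=J_{b_{n-1}(x)}\cdots J_{b_0(x)}:\ \mathbb C^r\to\mathcal E_{b_n(x)},$$
with $\psi_x=I$ if $n=0$. It depends only on the edges inside $b_n(x)$. For equal or adjacent sites $x,y$, put
$$\eta_{xy}=\sum_{j<n}\Delta_j\big(b_{j+1}(x)\cup b_{j+1}(y)\big).$$
All factors are contractions, so the errors in Lemma 4.2(c) add over the levels:
$$|\psi_xV_{xy}\psi_y^*-V_{b_n(x)b_n(y)}|\le C_M\eta_{xy},\qquad|\psi_x^*\psi_x-I|\le|\psi_x^*P_{b_n(x)}\psi_x-I|\le C_M\eta_{xx}. \tag{4.3}$$
The middle inequality uses $\psi_x^*P_{b_n(x)}\psi_x\le\psi_x^*\psi_x\le I$. For $x=y$, the first estimate compares $\psi_x\psi_x^*$ with $P_{b_n(x)}$.

## 5. The block fields are nearly flat

We need a qualitative starting estimate.

**Lemma 5.1.** *As $\beta\to\infty$, $\mathbb E|U_p-I|^2\to0$, uniformly over translation-invariant Gibbs measures.*

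*Proof.* Let $\Lambda$ be the edge set of a cube of side $L$. Let $\mathcal S$ be the sum of $N-\operatorname{Re}\operatorname{Tr}U_p=\frac12|U_p-I|^2$ over the plaquettes containing an edge of $\Lambda$. The DLR equations give
$$\mathbb E[e^{\beta\mathcal S}\mid U_{\Lambda^c}]=\Big(\int e^{-\beta\mathcal S}dU_\Lambda\Big)^{-1}.$$
Restrict each integration variable to the $\delta$-ball around $I$, which has Haar measure $h_\delta>0$. On this set $\mathcal S\le C(\delta L^d+L^{d-1})$. Apply Jensen's inequality and let $L\to\infty$ to obtain
$$\mathbb E|U_p-I|^2\le C\delta+C\beta^{-1}\log(1/h_\delta).$$
Let $\beta\to\infty$ and then $\delta\to0$. ∎

Define
$$\epsilon_n=\beta^{-1/2}M^{n/2}\ell_n=\beta^{-1/2}\big(C_1M^{4-d}\big)^{n/2},\qquad\bar\epsilon_n=\sum_{j=0}^n\epsilon_j,\qquad\bar\ell_n=\sum_{j=0}^n\ell_j .$$
By Theorem 4 and Lemma 4.1, $\epsilon_n$ controls the fluctuations of gauge-invariant functions of the level-$n$ field. We now show that it also controls the defect itself.

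**Proposition 5.2.** *There are constants $C_0$ and $\beta_1$, depending only on $d,G,\rho$, and a choice of $C_M$, such that the following holds. Suppose that the Gibbs measure is ergodic and*
$$\beta\ge\beta_1,\qquad\bar\epsilon_n\le1/C_M. \tag{5.1}$$
*Then $\|\Delta_n(p)\|_2\le C_0\,\epsilon_n$ for every plaquette $p$ of level $n$.*

*Proof.* We use induction on $n$. The induction hypothesis serves only to show that certain events have probability at least $0.9$. The constant $C_0$ obtained at the end does not depend on the constant in that hypothesis. We may therefore fix $C_0$ first and the $C_M$ in (5.1) afterwards.

Use the coordinates of the level-$n$ lattice. By translation invariance, assume that $p$ has corners $0,e_i,e_i+e_j,e_j$. Let $q=73^{r^2}+1$, and consider the plaquettes
$$p_s=p+2se_i,\qquad0\le s<q.$$
Let $D$ be the box formed by their $4q$ blocks. Let $\gamma_s$ be the loop that runs along the $i$-axis from $0$ to $2se_i$, goes around $p_s$ starting in the direction $e_i$, and returns along the axis. Define the curvature
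$$Y_s=V_{\gamma_s}-V_{\gamma_s}^* .$$

**Step 1: a good event.** The induction hypothesis and Lemma 4.2(a) give
$$\|\eta_{xy}\|_2\le C_M\bar\epsilon_n, \tag{5.2}$$
and also $\|\Delta_{n-1}(D)\|_2\le C_M\bar\epsilon_n$ if $n\ge1$.

Let $\mathcal G$ be the event that all level-$n$ links in $D$ are exact and that $\Delta_n(p_s)\le\frac15$ for all $s$. Under (5.1), $\mathbb P(\mathcal G)\ge0.9$. For $n\ge1$ this follows from Lemma 4.2(b) and Markov's inequality. For $n=0$ it follows from Lemma 5.1 and (4.2), because $V_{xy}$ is unitary whenever $\tilde\rho(X_{xy})$ is within $\frac13$ of $\rho(U_{xy})$.

On $\mathcal G$ the links are unitary maps between spaces of dimension $r$, and
$$\Delta_n(p_s)\le|Y_s|\le8\Delta_n(p_s). \tag{5.3}$$
To check this, let $h$ be the holonomy around $p_s$ and let $P$ be the projection at its base block. Then $|Y_s|=|h-h^*|$. Comparison with the nearest flat field gives $|h-h^*|\le8\Delta_n(p_s)$ and $|h-P|\le5\Delta_n(p_s)\le1$. The eigenvalues of $h$ on the range of $P$ therefore have arguments in $[-\pi/3,\pi/3]$, so $|h-P|\le|h-h^*|$. Finally, transporting an orthonormal basis along three sides of $p_s$ shows that $\Delta_n(p_s)\le|h-P|$.

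**Step 2: concentration.** The variables $\Delta_n(p_s)$ and $|Y_s-Y_t|$ are bounded, gauge-invariant, $C\ell_n$-Lipschitz functions of $X$ in a cube of side $2qM^n$. By Theorem 4 their standard deviations are at most $C\epsilon_n$.

Let $\mathcal C$ be the event that all these variables lie within $\kappa$ of their means. By Chebyshev's inequality, $\mathbb P(\mathcal C)\ge0.9$ for a suitable $\kappa=C\epsilon_n$. This step does not use the induction hypothesis. The variables $\Delta_n(p_s)$ have a common mean, which we call $\bar\Delta$.

**Step 3: reflection separates the curvatures.** Fix $s<t$. We show that some configuration in $\mathcal C\cap\mathcal G$ satisfies
$$|Y_s-Y_t|\ge\tfrac14\big(|Y_s|+|Y_t|\big). \tag{5.4}$$

Let $\theta$ be the coordinate reflection that exchanges the adjacent blocks $b'=(s+t)e_i$ and $b=(s+t+1)e_i$. It exchanges $p_s$ and $p_t$ and reverses their orientation. Define $Y$ in the same way as $Y_t$, but with the loop based at $b$, and put $Y'=\theta Y$.

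On $\mathcal G$ backtracks cancel. Transport along the axis from $b$ to $0$ then carries $Y$ to $Y_t$, and carries $V_{bb'}Y'V_{bb'}^*$ to $-Y_s$. Thus on $\mathcal G$,
$$|Y|=|Y_t|,\qquad|Y'|=|Y_s|,\qquad|Y+V_{bb'}Y'V_{bb'}^*|=|Y_t-Y_s|. \tag{5.5}$$

Choose a site $x\in b$ adjacent to its mirror image $y\in b'$, and set
$$\alpha=\psi_x\,\rho(u_{xy}),\qquad\alpha'=\psi_y\,\rho(u_{yx}),\qquad H=\alpha^*Y\alpha,\qquad H'=\alpha'^*Y'\alpha' .$$
The $r\times r$ matrix $H$ depends only on half-edges and noise on one side of the mirror, and $H'=\theta H$. Let $\hat H=H/|H|$, with $\hat H=0$ if $H=0$. The noises on the two sides are independent. Averaging over them and applying Theorem 3 gives $\mathbb E\langle\hat H,\theta\hat H\rangle\ge0$.

This inner product is at most $1$, so it is at least $-\frac12$ with probability at least $\frac13$. On that event $|H+H'|^2\ge|H|^2+|H'|^2-|H||H'|$, and hence
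$$|H+H'|\ge\tfrac12\big(|H|+|H'|\big). \tag{5.6}$$

Note that $\alpha\alpha'^*=\psi_x\rho(U_{xy})\psi_y^*$. By (4.2), (4.3), (5.1) and (5.2), with probability at least $0.9$ we have
$$|\alpha\alpha'^*-V_{bb'}|,\quad|\alpha\alpha^*-P_b|,\quad|\alpha'\alpha'^*-P_{b'}|,\quad|\alpha^*\alpha-I|\ \le\ \tfrac1{20}. \tag{5.7}$$
Since $0.3<\frac13$, some configuration in $\mathcal C\cap\mathcal G$ satisfies both (5.6) and (5.7).

For this configuration $P_bYP_b=Y$ and $P_{b'}Y'P_{b'}=Y'$. As $\alpha$ and $\alpha'$ are contractions, (5.7) gives
$$|H|\ge0.9|Y|,\qquad|H'|\ge0.9|Y'|,\qquad|\alpha(H+H')\alpha^*|\ge0.9|H+H'|,$$
and
$$\big|\alpha(H+H')\alpha^*-(Y+V_{bb'}Y'V_{bb'}^*)\big|\le0.1\big(|Y|+|Y'|\big).$$
Combining these with (5.5) and (5.6) proves (5.4), since $\frac12(0.9)^2-0.1>\frac14$.

**Step 4: packing.** Suppose that $\bar\Delta\ge10\kappa$. At the configuration found in Step 3, (5.3) and (5.4) give $|Y_s-Y_t|\ge\frac12(\bar\Delta-\kappa)$. On $\mathcal C$ this variable varies by at most $2\kappa$. So at *every* configuration in $\mathcal C\cap\mathcal G$, and for all $s\ne t$,
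$$|Y_s-Y_t|\ge\tfrac12(\bar\Delta-\kappa)-2\kappa\ge\tfrac14\bar\Delta,\qquad|Y_s|\le8(\bar\Delta+\kappa)\le9\bar\Delta .$$

Fix one such configuration. The $q$ operators $Y_s$ are anti-Hermitian on the range of $P_0$, so they lie in a real Euclidean space of dimension $r^2$. The open balls of radius $\bar\Delta/8$ around them are disjoint and lie in a ball of radius $73\bar\Delta/8$. Comparing volumes gives $q\le73^{r^2}$, a contradiction.

Hence $\bar\Delta<10\kappa$. Together with the variance bound of Step 2, this gives $\|\Delta_n(p)\|_2\le C_0\epsilon_n$, with $C_0$ determined by the constants in Step 2. ∎

## 6. Proofs of Theorems 1 and 2

**Proposition 6.1.** *Let $n\ge1$ and assume (5.1), with its constant $C_M$ enlarged if necessary. Then every translation-invariant Gibbs measure satisfies*
$$W(R,R)\ge\exp\big(-C_M\,M^n\,\bar\ell_n^{\,2}/\beta\big),\qquad R=M^n-1 .$$

*Proof.* Every translation-invariant Gibbs measure is a mixture of ergodic Gibbs measures [Ge, Chapter 14]. The bound is uniform, so we may assume ergodicity.

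The sites $x=0$ and $y=Re_1$ lie in the same block of level $n$. Put
$$f(X)=\chi(\psi_x^*\psi_y),\qquad\Psi=\mathbb E[f(X)\mid U].$$
Then $\Psi$ is an $r\times r$ contraction with the support required in Lemma 2.3. A gauge transformation sends it to $\rho(g_x)\Psi\rho(g_y)^{-1}$. By Lemma 4.1, (4.1) and telescoping, $\operatorname{Lip}(f)\le C_M\bar\ell_n$.

By (4.3), $|\psi_y^*\psi_x\psi_x^*\psi_y-I|\le C_M(\eta_{xx}+\eta_{yy})$. When the right side is at most $\frac12$, all singular values of $\psi_x^*\psi_y$ exceed $\frac23$, so $f$ is unitary. By (5.2) and Chebyshev's inequality, this happens with probability at least $1-C_M\bar\epsilon_n^{\,2}$. Apply (3.1) to the real coordinates of $f$, and note that $\bar\ell_n^{\,2}/\beta\le\bar\epsilon_n^{\,2}$. We obtain
$$W_\Psi(0)=\tfrac1r\mathbb E|\Psi|^2\ge1-C_M\bar\epsilon_n^{\,2}.$$

By gauge covariance, $W_\Psi(1)=\frac1r\mathbb E\langle\Psi(A),\Psi(A')\rangle$, with $A,A'$ as in Lemma 3.1. Applying that lemma to the real coordinates of $f$ gives
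$$W_\Psi(0)-W_\Psi(1)=\tfrac1{2r}\mathbb E|\Psi(A)-\Psi(A')|^2\le C_M\bar\ell_n^{\,2}/\beta .$$
Both error terms are at most $\frac14$ once the constant in (5.1) is large enough. Lemma 2.3 now yields
$$W(R,R)^{1/4}\ge W_\Psi(R)\ge W_\Psi(0)\Big(\frac{W_\Psi(1)}{W_\Psi(0)}\Big)^{R}\ge\exp\Big(-C_M\big(\bar\epsilon_n^{\,2}+R\,\bar\ell_n^{\,2}/\beta\big)\Big).$$
Finally, $\bar\epsilon_n^{\,2}\le M^n\bar\ell_n^{\,2}/\beta$. ∎

*Proof of Theorem 1.* Let $d\ge5$ and $M=4C_1$. Then $\ell_j\le2^{-j}$ and $\epsilon_j\le2^{-j}\beta^{-1/2}$. So for large $\beta$, condition (5.1) holds for all $n$ simultaneously.

Given $R,T$, choose $n$ with $M^{n-1}\le\max(R,T)<M^n$. Monotonicity of $W$ and Proposition 6.1 give
$$W(R,T)\ge W(M^n-1,M^n-1)\ge e^{-CM^n/\beta}\ge e^{-CM(R+T)/\beta}.$$
Since $M$ depends only on $d$, this proves the theorem. ∎

*Proof of Theorem 2.* Whenever Proposition 6.1 applies, (2.2) gives
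$$\sigma\le C_M\,M^{-n}\,\bar\ell_n^{\,2}/\beta. \tag{6.1}$$
For $d\le4$ we have $\bar\epsilon_n\le2\epsilon_n$, since $C_1\ge4$.

Let $d=4$, so that $\epsilon_n^2=C_1^n/\beta$. Take $n=\lfloor\log\beta/(2\log C_1)\rfloor$, which gives $\bar\epsilon_n\le2\beta^{-1/4}$. Take $M=\lfloor\beta^a\rfloor$, with $a>0$ so small that the constants $C_M$ in (5.1) and (6.1) are at most $\frac12\beta^{1/4}$ for large $\beta$. Then (5.1) holds, and
$$\sigma\le C_M\bar\epsilon_n^{\,2}M^{-n}\le M^{-n}\le e^{-c(\log\beta)^2}.$$

Let $d=3$, so that $\ell_n^2=C_1^n$ and $\epsilon_n^2=(C_1M)^n/\beta$. Fix $M$, and let $n$ be the largest integer with $2\epsilon_n\le1/C_M$, for the constant in (5.1). Then $M^n\bar\ell_n^{\,2}/\beta\le4\epsilon_n^2\le1$, so (6.1) gives $\sigma\le C_MM^{-2n}$. By maximality of $n$,
$$M^n\ge c(M)\,\beta^{\log M/\log(C_1M)}.$$
The exponent tends to $1$ as $M\to\infty$, so it suffices to choose $M$ large in terms of $\varepsilon$. ∎

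## References

- [ADC] M. Aizenman, H. Duminil-Copin, *Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models*, Ann. of Math. 194 (2021).
- [AMMSS] E. Abbe, L. Massoulié, A. Montanari, A. Sly, N. Srivastava, *Group synchronization on grids*, Math. Stat. Learn. 1 (2018).
- [Ba] T. Bałaban, *Averaging operations for lattice gauge theories*, Comm. Math. Phys. 98 (1985).
- [BS] C. Borgs, E. Seiler, *Lattice Yang–Mills theory at nonzero temperature and the confinement problem*, Comm. Math. Phys. 91 (1983).
- [CNS] S. Cao, R. Nissim, S. Sheffield, *Dynamical approach to area law for lattice Yang–Mills*, arXiv preprint (2025).
- [Cr] M. Creutz, *Confinement and the critical dimensionality of space-time*, Phys. Rev. Lett. 43 (1979).
- [FILS] J. Fröhlich, R. Israel, E. Lieb, B. Simon, *Phase transitions and reflection positivity I*, Comm. Math. Phys. 62 (1978).
- [FS] J. Fröhlich, T. Spencer, *Massless phases and symmetry restoration in abelian gauge theories and spin systems*, Comm. Math. Phys. 83 (1982).
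- [FSS] J. Fröhlich, B. Simon, T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Comm. Math. Phys. 50 (1976).
- [Ge] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, de Gruyter (1988).
- [GM] M. Göpfert, G. Mack, *Proof of confinement of static quarks in 3-dimensional U(1) lattice gauge theory for all values of the coupling constant*, Comm. Math. Phys. 82 (1982).
- [Gu] A. Guth, *Existence proof of a nonconfining phase in four-dimensional U(1) lattice gauge theory*, Phys. Rev. D 21 (1980).
- [Ki] C. King, *Deconfining phase transition in the U(1) model with Wilson's action*, Comm. Math. Phys. 105 (1986).
- [KT] T. Kovács, E. Tomboulis, *Absence of confinement in the absence of vortices*, arXiv:hep-lat/9806030.
- [N] R. Nissim, *U(N) lattice Yang–Mills in the 't Hooft regime*, arXiv preprint (October 2025).
- [OS] K. Osterwalder, E. Seiler, *Gauge field theories on a lattice*, Ann. Phys. 110 (1978).
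- [Q] Z. Qiu, *Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and O(N)*, arXiv:2611.35889.
- [Se1] E. Seiler, *Upper bound on the color-confining potential*, Phys. Rev. D 18 (1978).
- [Se2] E. Seiler, *Gauge Theories as a Problem of Constructive Quantum Field Theory and Statistical Mechanics*, Lecture Notes in Physics 159 (1982).
- [SY] B. Simon, L. Yaffe, *Rigorous perimeter law upper bound on Wilson loops*, Phys. Lett. B 115 (1982).
- [SZZ] H. Shen, R. Zhu, X. Zhu, *A stochastic analysis approach to lattice Yang–Mills at strong coupling*, Comm. Math. Phys. 400 (2023).
- [To] T. S. Tomar, *Area law for three-dimensional U(1) lattice gauge theory with the Wilson action at every coupling*, arXiv:2611.38488.
- [TY] E. Tomboulis, L. Yaffe, *Finite temperature SU(2) lattice gauge theory*, Comm. Math. Phys. 100 (1985).
- [W] K. Wilson, *Confinement of quarks*, Phys. Rev. D 10 (1974).
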